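\documentclass{amsart}
\usepackage{amsmath,amssymb}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\cA}{\mathcal A}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\cX}{\mathcal X}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\slp}{sl}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{quest}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title{Generic thinness of the spectrum for strictly ergodic Schr\"odinger operators}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that, over a strictly ergodic homeomorphism of a finite-dimensional compact space, a generic continuous sampling function gives a Schr\"odinger spectrum of zero Lebesgue measure if and only if the range of the Schwartzman asymptotic cycle is dense. This solves a problem of Damanik and Lenz for this class of base maps. If in addition the entropy vanishes, as it does for the skew-shift and for torus translations of any dimension, the generic spectrum has Hausdorff dimension zero.
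\end{abstract}

\maketitle

\section{Introduction}

Schr\"odinger cocycles are basic examples of forced circle maps, and their mode-locked energies are those outside the spectrum. Density of mode-locking therefore means that the spectrum is a Cantor set. It gives no information on the size of this set.

\begin{definition}
Let $g$ be a strictly ergodic (minimal and uniquely ergodic) homeomorphism of a compact metric space $X$. For $f\in C(X)$, we denote by $\Sigma(f)$ the spectrum of the operator
\[
(H\psi)(n)=\psi(n+1)+\psi(n-1)+f(g^nx)\psi(n)
\]
on $\ell^2(\Z)$. It does not depend on $x\in X$.
\end{definition}

Avila, Bochi and Damanik \cite{ABD1,ABD2} proved, under a finite-dimensionality assumption, that $\Sigma(f)$ is a Cantor set for generic $f$ unless gap labelling forbids it. The corresponding problem for the measure is stated by Damanik and Lenz in \cite{DL}.

\begin{quest}\label{quest}
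For which base maps $g$ does $\Sigma(f)$ have zero Lebesgue measure for a generic $f\in C(X)$?
\end{quest}

This property holds for odometers \cite{A}, where Hausdorff dimension zero is also known (see \cite{DF2}), and for aperiodic subshifts satisfying Boshernitzan's condition \cite{DL}. In both cases $X$ is totally disconnected and the dynamics has very low complexity. For circle rotations, Avila, Damanik and Zhang \cite{ADZ} raised the question and proved that the density of states is generically singular. For almost every translation of $\T^2$, Chaika, Damanik, Fillman and Gohlke \cite{CDFG} obtained zero measure for many \emph{discontinuous} sampling functions, and asked whether any continuous multi-frequency example exists. The question is recalled as open in \cite{AD2}, for quasi-periodic and more general bases.

In this paper we answer Question \ref{quest} for all finite-dimensional strictly ergodic systems. We assemble local perturbations along a stratification, as did Wang and Zhang \cite{WZ}, who proved density of mode-locking for forced circle diffeomorphisms.

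\subsection{Statements of the main results}
From now on, $X$ has finite covering dimension $d$, and $g$ is strictly ergodic with invariant measure $\nu$.

\begin{definition}
The \emph{range of the Schwartzman asymptotic cycle} is the group $G(g)$ of the numbers $\int\varphi\,d\nu$, where $\varphi\in C(X)$ satisfies $\varphi=\Theta\circ g-\Theta \bmod 1$ for some continuous $\Theta:X\to\R/\Z$.
\end{definition}

\begin{theorem}\label{thm1}
If $G(g)$ is dense in $\R$, then $\Sigma(f)$ has zero Lebesgue measure for all $f$ in a dense $G_\delta$ subset of $C(X)$. Otherwise $\Sigma(f)$ has positive measure for every $f\in C(X)$.
\end{theorem}

\begin{theorem}\label{thm2}
If $G(g)$ is dense in $\R$ and $g$ has zero entropy, then $\Sigma(f)$ has Hausdorff dimension zero for all $f$ in a dense $G_\delta$ subset of $C(X)$.
\end{theorem}

The second assertion of Theorem \ref{thm1} is a direct consequence of gap labelling. The group $G(g)$ is dense for every strictly ergodic homeomorphism of a Cantor set, whatever its entropy, and for some mixing analytic diffeomorphisms of $\T^3$; see \cite[\S1.2]{ABD2}. We do not determine the generic Hausdorff dimension when the entropy is positive.

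\subsection{Application to the skew-shift and to torus translations}

\begin{cor}
Let $g$ be the skew-shift $(x,y)\mapsto(x+\alpha,y+x)$ with $\alpha$ irrational, or a minimal translation of $\T^d$, $d\geq1$. For a generic continuous $f$, the spectrum is a Cantor set of Hausdorff dimension zero.
\end{cor}

\begin{proof}
These maps are strictly ergodic and have zero entropy. Taking the first coordinate for $\Theta$, we see that $G(g)$ contains an irrational number. It also contains $\Z$. Hence Theorem \ref{thm2} applies.
\end{proof}

In particular, the question in \cite{CDFG} has a positive answer for every minimal translation. For regular sampling functions at large coupling, by contrast, the spectrum can be an interval over translations \cite{GSV} and can contain intervals over the skew-shift \cite{Kr}.

\subsection{Idea of the proof}
In \cite{WZ}, a perturbation of finite length steers one orbit to a prescribed point, and a monotone parameter then adjusts the derivative along this orbit without moving it \cite[Lemma 4.3, Proposition 5.1]{WZ}. These perturbations depend continuously on the data, so they can be assembled along the stratification of \cite{ABD2}. The density of $G(g)$ makes the prescribed points compatible. This locks one parameter value, whereas we have to lock almost all energies at once.

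We start from a step function with small spectrum and remove its discontinuities, one stratum at a time. Interpolating across a discontinuity creates an eigenvalue which moves through the gaps and would fill them. To prevent this we place nearby a row of small bumps, called \emph{carriers}, each having an eigenvalue on a fine grid. While the moving eigenvalue passes between two grid points $\lambda$ and $\mu$, one carrier approaches and steers the solutions at both energies, so that the coupled system has the constant eigenvalues $\lambda$ and $\mu$. As $\mu-\lambda$ is small, this amounts to prescribing an orbit and a derivative, as in \cite{WZ}.

Carriers have unwanted eigenvalues of their own. We order the energies by a \emph{height} for which these lie lower by a fixed amount, and treat them by further carriers. The process ends after finitely many steps. There is one obstruction, the net number of eigenvalues that cross a gap at a discontinuity. We remove it beforehand, using the density of $G(g)$.

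\subsection{Notations}
For $A\subset\R$, let $[A]_\tau$ be its closed $\tau$-neighborhood. For $0<s\le1$, let $|A|_s$ be the infimum of $\sum|I_k|^s$ over all countable covers of $A$ by open intervals. Thus $|A|_1=|A|$ is the Lebesgue measure.

A \emph{potential} is a bounded function $V:\Z\to\R$. It is \emph{local} if it has finite support. We write $H_V$ for its Schr\"odinger operator, $\sigma(V)$ for the spectrum, and $\cN(V,J)$ for the rank of the spectral projection on $J$. A \emph{gap} is any component of $\R\setminus\sigma(V)$. Norms of potentials and of functions on $X$ are sup norms, but convergence of potentials means bounded pointwise convergence.

\section{Preliminary}

\subsection{Local perturbations and their charge}
We use the following standard facts (see \cite{DF1}). For every compact interval $J$,
\begin{equation}\label{pert}
\sigma(V+W)\subset\sigma(V)+[\inf W,\sup W],\qquad \cN(V+W,J)\le\cN(V,[J]_{\|W\|}).
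\end{equation}
If $V_k\to V$, every point of $\sigma(V)$ is a limit of points of $\sigma(V_k)$. For $E\notin\sigma(V)$, the transfer matrices are uniformly hyperbolic, and there are independent solutions $\psi^\pm_E$ of $H_V\psi=E\psi$ which decay at $\pm\infty$. Their directions are analytic in $E$. As long as $\dist(E,\sigma(V))$ is bounded below, these directions are continuous in $(V,E)$ and the hyperbolicity constants are uniform.

Identify $\theta\in\R/\Z$ with the direction of $(\cos\pi\theta,\sin\pi\theta)$. Let $F_t:\R\to\R$ be a lift, continuous in $t$, of the action of $\left(\begin{smallmatrix}t&-1\\1&0\end{smallmatrix}\right)$. The directions of $(\psi_E^\pm(n),\psi_E^\pm(n-1))$ lift to orbits $\theta^\pm(n+1)=F_{E-V(n)}(\theta^\pm(n))$ with $0<\theta^--\theta^+<1$.

\begin{definition}
Let $E\notin\sigma(V)$ and let $W$ be local. Let $\tilde\theta^\pm$ be the orbits for $V+W$ that agree with $\theta^\pm$ near $\pm\infty$. The \emph{charge} is the integer
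\[
q_E(V+W,V)=\lfloor\tilde\theta^-(n)-\tilde\theta^+(n)\rfloor ,
\]
which does not depend on $n$.
\end{definition}

This is Krein's spectral shift, in the form given by oscillation theory. The difference $\tilde\theta^-(n)-\tilde\theta^+(n)$ is strictly decreasing in $E$ on each gap of $V$, and it is an integer exactly at the eigenvalues of $V+W$. This gives the following properties.
\begin{itemize}
\item[(C1)] In a gap of $V$, the spectrum of $V+W$ consists of isolated simple eigenvalues. The charge is constant between them and drops by one at each.
\item[(C2)] If the three potentials differ locally and $E\notin\sigma(V)\cup\sigma(V')$, then $q_E(V'',V)=q_E(V'',V')+q_E(V',V)$.
\item[(C3)] Let $(V,W,E)$ vary with $W$ supported in a fixed finite set and $\dist(E,\sigma(V))$ bounded below. Then the eigenvalues near $E$ vary continuously, and the charge is locally constant where $E\notin\sigma(V+W)$. In a compact family, the eigenvalues in this range are uniformly separated from one another.
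\end{itemize}

\subsection{Sparse perturbations}
The next lemma is the usual IMS localization.

\begin{lemma}\label{ims}
Let $(W_i)$ be a nonempty, uniformly bounded family of potentials, supported in intervals at mutual distance at least $L$. For every compact interval $J$,
\[
\cN\Big(V+\sum_iW_i,J\Big)\le\sum_i\cN(V+W_i,[J]_{4/L}).
\]
\end{lemma}

\begin{proof}
Take $\chi_i$ with $\sum\chi_i^2=1$, equal to $1$ on the $i$-th interval, and given between consecutive intervals by the cosine and sine of a linear function. The isometry $\iota\psi=(\chi_i\psi)_i$ intertwines $H=H_{V+\sum W_i}$ and $H'=\bigoplus H_{V+W_i}$ up to an error of norm at most $\pi/L$. Write $J=[E-\rho,E+\rho]$. If the inequality fails, some unit vector $\psi$ in the range of $1_J(H)$ has $\iota\psi$ orthogonal to the range of $1_{[J]_{4/L}}(H')$. Then $\rho+4/L\le\|(H'-E)\iota\psi\|\le\rho+\pi/L$, which is absurd.
\end{proof}

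Let $\mathcal F$ be a compact set of pairs $(V,W)$, where all $V$ have the same spectrum and all $W$ are supported in the same finite set. We call $V+\sum W_i$ \emph{$L$-sparse} if each $(V,W_i)$ is the translate by some $n_i\in\Z$ of an element of $\mathcal F$, and the $n_i$ are at least $L$ apart.

\begin{lemma}\label{sparse}
Let $K$ be a compact set disjoint from $\sigma(V)\cup\sigma(V+W)$ for all $(V,W)\in\mathcal F$. The following holds for $L$ large.
\begin{enumerate}
\item The spectra of $L$-sparse potentials stay at a uniformly positive distance from $K$.
\item Let $U=V+\sum W_i$ and $U'=V'+\sum W'_i$ be $L$-sparse. Assume that $V'-V$ is local and that the two sums have the same terms outside a bounded set. Then for $E\in K$,
\[
q_E(U',U)=q_E(V',V)+\sum q_E(V'+W'_i,V')-\sum q_E(V+W_i,V),
\]
where the sums run over the terms located in a sufficiently large interval $[-M,M]$.
\end{enumerate}
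\end{lemma}

\begin{proof}
Item (1) follows from (C3) and Lemma \ref{ims}. For large $L$, every $L$-sparse $U$ satisfies $q_E(U,U-W_i)=q_E(V+W_i,V)$ on $K$. Indeed, along a sequence of counterexamples with $L\to\infty$ and $n_i=0$, we could assume that $(V,W_i,E)$ converges. Then $U-W_i$ and $V$ have the same limit, contradicting (C3).

Now remove from $U$ and $U'$, one at a time, the terms located in $[-M,M]$. The remaining potentials differ by $V'-V$ and tend to $V$ and $V'$ as $M\to\infty$. Item (2) follows from (C2) and (C3).
\end{proof}

\section{A reduction from stratification}\label{secstrat}

Except in the proof of the second assertion of Theorem \ref{thm1}, we assume that $G(g)$ is dense. Then $X$ is infinite, so it has no periodic points and no isolated points.

\subsection{Dynamical stratification}
General position statements like the following go back to \cite{Ku}. They play the role of the mild sets in \cite{ABD2,WZ}.

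\begin{lemma}
There is a dense sequence $(v_i)$ in $C(X)$ such that, for every $x$, at most $d$ pairs $(i,n)\in\mathbb N\times\Z$ satisfy $v_i(g^nx)=0$.
\end{lemma}

\begin{proof}
Fix distinct pairs $(i_0,n_0),\dots,(i_d,n_d)$. Cover $X$ by finitely many compact sets $C$ such that the sets $g^nC$, $n\in\{n_0,\dots,n_d\}$, are disjoint. By Tietze's theorem, the components of $(v_{i_l}\circ g^{n_l})_l:C\to\R^{d+1}$ can be perturbed independently. Since $\dim C\le d$, a small perturbation omits the origin \cite[Theorem VI.1]{HW}. So the absence of a common zero is an open and dense condition in $C(X)^{\mathbb N}$. Density of the sequence is also a residual condition, and we conclude by Baire's theorem.
\end{proof}

We call the sets $\{v_i\circ g^n=0\}$ \emph{walls}. A \emph{$k$-stratum} is an intersection of $k$ walls with distinct indices $(i,n)$. An orbit visits a given wall at most $d$ times, so walls are nowhere dense and $\nu$-null. The set $X^\circ$ of points lying on no wall is invariant, dense and of full measure.

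\begin{definition}
Let $\cA_k$ be the set of bounded functions on $X^\circ$ that extend continuously to the complement of finitely many $k$-strata. Thus $\cA_1\supset\dots\supset\cA_{d+1}=C(X)$. A \emph{step function} is an element of $\cA_1$ with finitely many values. A \emph{step set} is a subset of $X^\circ$ whose indicator is a step function.
\end{definition}

By unique ergodicity, Birkhoff averages of functions in $\cA_1$ converge uniformly on $X^\circ$. Covering $X$ by small sets of the form $\{v_i>0\}$, we obtain three further facts.
\begin{itemize}
\item Every continuous function is a uniform limit of step functions.
\item Every nonempty open set contains a nonempty step set. Its return times are bounded, and they are large if the open set is small.
\item Every continuous $\Theta:X\to\R/\Z$ has a lift $\hat\Theta:X\to[-1,1]$ which is continuous off finitely many walls. The indices $i$ of these walls can avoid any given finite set.
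\end{itemize}

For $u\in\cA_1$ and $x\in X^\circ$, put $V^u_x(n)=u(g^nx)$. Let $Y(u)$ be the closure of $\{(x,V_x^u):x\in X^\circ\}$ in $X\times\R^\Z$. The product $T$ of $g$ and the shift acts minimally on $Y(u)$, because $x\mapsto V^u_x$ is continuous on $X^\circ$ and $g$ is minimal. Hence all $(x,V)\in Y(u)$ have the same spectrum $\Sigma(u)=\sigma(V)$. If $(x,V)$ and $(x,V')$ belong to $Y(u)$, then $V'-V$ is local.

\begin{definition}
An energy $E$ is \emph{neutral} for $u$ if $E\notin\Sigma(u)$ and $q_E(V',V)=0$ whenever $(x,V),(x,V')\in Y(u)$.
\end{definition}

By (C1), this property depends only on the gap that contains $E$.

\subsection{Reduction of the main theorems}
Fix $f\in C(X)$, $s\in(0,1]$ and $r,\delta>0$.

\begin{prop}\label{propA}
If $s=1$, or if $g$ has zero entropy, there is a step function $u$ with $\|u-f\|<r$ and $|\Sigma(u)|_s<\delta$.
\end{prop}

\begin{prop}\label{propB}
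Let $u$ be a step function with $\|u-f\|<r$, and let $K$ be a compact set disjoint from $\Sigma(u)$. There are a step function $u'$ with $\|u'-f\|<4r$ and a compact set $K'\subset K$ of neutral energies for $u'$ with $|K\setminus K'|_s<\delta$.
\end{prop}

\begin{prop}\label{propC}
Let $1\le k\le d$ and $u\in\cA_k$, with $\|u-f\|<r$. Let $K$ be a compact set of neutral energies for $u$. There are $u'\in\cA_{k+1}$ with $\|u'-f\|<4r$ and a compact set $K'\subset K$ of neutral energies for $u'$ with $|K\setminus K'|_s<\delta$.
\end{prop}

\begin{proof}[Proof of Theorems \ref{thm1} and \ref{thm2}]
Let $s$ and $u$ be as in Proposition \ref{propA}, with $4^{d+1}r<1$. Let $K$ be the complement in $[-\|f\|-3,\|f\|+3]$ of an open set $O\supset\Sigma(u)$ with $|O|_s<\delta$. Apply Proposition \ref{propB} once and Proposition \ref{propC} $d$ times. We obtain $f'\in C(X)$ with
\[
\|f'-f\|<4^{d+1}r,\qquad|\Sigma(f')|_s<(d+2)\delta .
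\]
So the sets $\{f:|\Sigma(f)|_s<1/n\}$ are dense. They are open by \eqref{pert}. We intersect them over $n$, and also over rational $s$ if the entropy vanishes.

If $G(g)$ is not dense, it is discrete. By the gap labelling theorem (\cite{J}; see \cite[\S1.1]{ABD2}), distinct bounded gaps have distinct labels in $G(g)\cap(0,1)$. Thus $\Sigma(f)$ has finitely many gaps. Having no isolated points, it contains an interval.
\end{proof}

\section{Density of thin spectrum among step functions}

In this section we prove Proposition \ref{propA}. For a word $B\in\R^n$, let $H_B$ be the corresponding $n\times n$ Schr\"odinger matrix and $M_B(E)$ the transfer matrix. The upper left entry of $M_B(E)$ is $P_B(E)=\det(E-H_B)$. A \emph{word of $u$} is a finite segment of some $V_x^u$. We write $\gamma_u(E)$ for the Lyapunov exponent.

\begin{definition}
Let $\cJ$ be a finite union of compact intervals. A step function $u$ is \emph{$(c,\epsilon)$-insulating} on $\cJ$ if, for all large $N$, each word of $u$ of length between $N$ and $2N$ is $\epsilon$-close to a word $B$ whose \emph{exceptional set} $\{E\in\cJ:|P_B(E)|<e^{cN}\}$ has measure less than $e^{-cN}$.
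\end{definition}

The next lemma uses fractional moments, as in \cite{AM}. Its second part also uses Avila's device of alternating finitely many perturbations \cite{A}.

\begin{lemma}\label{insul}
Let $u$ be a step function and let $\epsilon>0$.
\begin{enumerate}
\item If $\gamma_u\ge\gamma>0$ on a compact set $K$, then $u$ is $(\gamma/5,\epsilon)$-insulating on a neighborhood of $K$.
\item If $|\Sigma(u)|<\epsilon$, then on any compact interval $u$ is $(c,\epsilon)$-insulating for some $c>0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Cut a word as $j_0B_1j_1\cdots B_mj_m$, where each \emph{joint} $j_i$ has two letters. Add to the letters of the joints independent random variables, uniform in $[0,\epsilon]$, and call the result $B$.

The four entries of $M_{j_i}$ are linearly independent polynomials in the two letters. So for unit vectors $v,v'$, the polynomial $\langle v',M_{j_i}v\rangle$ has a coefficient bounded away from zero, and it is affine in each letter. Applying twice the bound $\mathbb E|a\omega+b|^{-1/2}\le C\max(|a|,|b|)^{-1/2}$, we get $\mathbb E|\langle v',M_{j_i}v\rangle|^{-1/2}\le C$. Every matrix $M$ satisfies $\|Mv\|\ge\|M\|\,|\langle v',v\rangle|$ for all $v$ and a suitable unit vector $v'$. Integrating over the joints from the last to the first gives
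\begin{equation}\label{fm}
\mathbb E|P_B(E)|^{-1/2}\le C^{m+1}\prod_{i=1}^m\|M_{B_i}(E)\|^{-1/2}.
\end{equation}
Here $C$ depends only on $\epsilon$ and on bounds for $E$ and the letters.

(1) Take a nonempty step set $O$ with return times at least $\ell$. For $x\in O$, let $\Lambda_E(x)$ be the logarithm of the norm of the transfer matrix up to the first return, and put $\Lambda_E=0$ off $O$. By submultiplicativity, $\int\Lambda_E\,d\nu\ge\gamma_u(E)$. There are finitely many return words. Hence $\int\Lambda_E\,d\nu>0.9\gamma$ on a neighborhood $\cJ$ of $K$, and the Birkhoff averages of $\Lambda_E$ converge uniformly in $x$ and $E\in\cJ$.

Put joints at both ends of the word and at the visits to $O$ between them. Each joint costs a factor bounded independently of $\ell$. Thus, if $\ell$ and then $N$ are large, \eqref{fm} is at most $e^{-0.4\gamma N}$. For $c=\gamma/5$, Markov's inequality bounds the expected measure of the exceptional set by $|\cJ|e^{-0.3\gamma N}<e^{-cN}$.

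(2) By compactness there are $t_1,\dots,t_k\in[0,\epsilon]$ such that, for each $E$ in the interval, some $E-t_l$ is at a definite distance from $\Sigma(u)$. Take the $B_i$ of length $\ell$, except the last, and add to them the constants $t_1,\dots,t_k$ cyclically. For each $E$, one out of every $k$ of their transfer matrices has norm at least $e^{c'\ell}$, where $c'>0$ does not depend on large $\ell$. For $\ell$ large, \eqref{fm} is therefore exponentially small in $N$, and we conclude as before.
\end{proof}

Suppose that $u$ is $(c,\epsilon)$-insulating on $\cJ$, and let $N$ be large. By subdividing the return intervals of a small step set, we obtain a step set with return times between $N+1$ and $2N+1$. Let $n_i$ be the visits of an orbit to it. Replace the word on each \emph{block} $(n_i,n_{i+1})$ by a perturbation $B_i$ as in the definition, chosen as a function of that word. This defines a step function $u_N$ with $\|u_N-u\|\le\epsilon$.

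Let $\Lambda_i$ be the new word on $(n_{i-1},n_{i+1})$. Let $\cX_i$ consist of the eigenvalues of $H_{\Lambda_i}$ and of one point from each component of the exceptional sets of $B_{i-1}$ and $B_i$. Then $\#\cX_i\le9N$, and for $E\in\cJ$,
\begin{equation}\label{crit}
\dist(E,\cX_i)\ge3e^{-cN}\ \text{ for all }i\quad\Longrightarrow\quad E\notin\Sigma(u_N).
\end{equation}
Indeed, $\bigoplus(E-H_{B_i})$ is then invertible, as there are finitely many different blocks. Its Schur complement is a tridiagonal matrix indexed by the $n_i$. The off-diagonal entries have modulus $|P_{B_i}(E)|^{-1}\le e^{-cN}$. The diagonal entries are $\langle\delta_{n_i},(E-H_{\Lambda_i})^{-1}\delta_{n_i}\rangle^{-1}$, of modulus at least $3e^{-cN}$. So the Schur complement is invertible.

\begin{lemma}\label{gain}
For each $\gamma\in(0,1)$ there is $\beta>0$ with the following property. If $u$ is a step function and $\gamma_u\ge\gamma$ on a compact set $K$, then there are step functions $u'$ arbitrarily close to $u$ with $|K\setminus\Sigma(u')|\ge\beta|K|$.
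\end{lemma}

\begin{proof}
Construct $u_N$ from Lemma \ref{insul}(1), with $c=\gamma/5$ and $\epsilon$ small. Put $p=c/100$, $n=9N$ and $M=\lceil e^{3pn}\rceil$.

For large $N$ there is a set $S\subset\Z/M\Z$ with $\#S\ge pM/2$ such that every set of at most $n$ elements has a translate disjoint from $S$. To see this, put each element in $S$ independently with probability $p$. A given set has at least $M/n^2$ pairwise disjoint translates. All of them meet $S$ with probability at most $\exp(-(1-p)^nM/n^2)\le\exp(-e^{pn}/n^2)$, and there are at most $M^n$ nonempty sets to consider.

For $k\ge0$ let $\eta_k=(10M)^{-k}/N$. For $k=1,2,3$, let $S_k$ be the union of the middle thirds of the intervals $z_k+\eta_k[l,l+1]$ with $l\bmod M\in S$. Averaging over the $z_k$, we can arrange that $K_1=K\cap S_1\cap S_2\cap S_3$ has measure at least $(p/6)^3|K|$.

Color the sites $n_i$ with three colors, by a step function, so that consecutive ones have different colors. For $k=1,2,3$ in turn, and for each $n_i$ of color $k$, add a constant to the potential on $(n_{i-1},n_{i+1})$. At each stage we recompute the eigenvalues in all the $\cX_i$, and translate their other points together with the corresponding blocks. By the choice of $S$, a constant in $[0,M\eta_k]=[0,\eta_{k-1}/10]$ puts $\cX_i$ at distance at least $\eta_k/3$ from $S_k$. The later stages move its points by at most $\eta_k/5$.

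In the end each $\cX_i$ is at distance at least $\eta_3/10>3e^{-cN}$ from $K_1$. Each block has been shifted by at most $1/N$, and $[K]_{1/N}\subset\cJ$ for large $N$. So the proof of \eqref{crit} shows that $K_1$ misses the spectrum of the resulting step function.
\end{proof}

\begin{proof}[Proof of Proposition \ref{propA}]
Let first $s=1$. Avila and Damanik \cite[proof of Theorem 1]{AD1} showed that, for any non-atomic ergodic measure, a generic continuous function has positive Lyapunov exponent at almost every energy. So we may assume that $\gamma_f>0$ almost everywhere.

The Thouless formula reads $\gamma_u(E)=\int_0^1\log|E-\lambda_u(t)|\,dt$, where $\lambda_u$ is the quantile function of the density of states, and $|\lambda_u-\lambda_f|\le\|u-f\|$. Hence $\gamma_u\to\gamma_f$ in $L^1_{\rm loc}$ as $\|u-f\|\to0$. After decreasing $r$, we can therefore find $\gamma\in(0,1)$ such that
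\[
|\{E\in\Sigma(u):\gamma_u(E)<\gamma\}|<\delta/2
\]
for all step functions $u$ with $\|u-f\|<r$.

Suppose that such a $u$ has $|\Sigma(u)|\ge\delta$. The set $K=\Sigma(u)\cap\{\gamma_u\ge\gamma\}$ is compact, by upper semicontinuity, and $|K|\ge\delta/2$. By Lemma \ref{gain} and \eqref{pert}, there is a step function $u'$ with $\|u'-f\|<r$ and $|\Sigma(u')|\le|\Sigma(u)|-\beta\delta/4$. This can be repeated only finitely often, which proves the case $s=1$.

Now let $g$ have zero entropy. Choose $u$ with $\|u-f\|<r/2$ and $|\Sigma(u)|<r/2$. The subshift generated by $u$ is uniquely ergodic, and its invariant measure is a factor of $\nu$. So $u$ has $e^{o(N)}$ words of length at most $4N+1$. Construct $u_N$ from Lemma \ref{insul}(2), with $\epsilon=r/2$ and an interval containing all the spectra involved. There are $e^{o(N)}$ different words $\Lambda_i$. By \eqref{crit}, $\Sigma(u_N)$ is covered by $e^{o(N)}$ intervals of length $6e^{-cN}$. Thus $|\Sigma(u_N)|_s\to0$.
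\end{proof}

\section{Carriers and neutral energies}\label{seccar}

In the rest of the paper we fix $u\in\cA_1$ with $\|u-f\|<r$, and a compact set $K$ disjoint from $\Sigma=\Sigma(u)$. We write $Y=Y(u)$. To prove Propositions \ref{propB} and \ref{propC}, we may enlarge $K$ so that its intersection with each gap is connected. Let $(a_j,b_j)$, $1\le j\le m$, be the gaps that meet $K$, other than $(-\infty,\min\Sigma)$, and let $K_j=K\cap(a_j,b_j)$. Fix also $x_0\in X^\circ$, and put $V_0=V^u_{x_0}$.

A family of potentials depending on $y\in Y$ and on some real positions is \emph{equivariant} if it is shifted when we apply $T$ to $y$ and subtract $1$ from the positions. Compactness of parameter sets is always understood modulo this action.

\subsection{The height}
Let $\sigma(V)=\Sigma$, and let $W\ge0$ with $\|W\|<b_i-a_i$. Then
\begin{equation}\label{mono}
\max\big(\sigma(V+W)\cap(-\infty,b_i)\big)\ \text{ is nondecreasing in }W.
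\end{equation}
Indeed, for $z\in(a_i+\|W\|,b_i)$, the operator $(z-H_{V+W})^{-1}$ is nondecreasing in $W$.

\begin{lemma}\label{tie}
There are arbitrarily small nonnegative $Q_1,\dots,Q_m\in C(X)$ such that the numbers $A_{ij}=\max(\Sigma(u+Q_j)\cap(-\infty,b_i))$ satisfy $A_{ii}>a_i$, and $A_{ii}>A_{ij}$ for $j\ne i$.
\end{lemma}

\begin{proof}
Let $P=\epsilon1_{[-L,L]}$ with $\epsilon$ small. Since $V_0+P\to V_0+\epsilon$ as $L\to\infty$, for large $L$ the potential $V_0+P$ has an eigenvalue in each $(a_i,b_i)$. Let $e_i(P)$ be the largest one, and $\phi_i$ its normalized eigenfunction.

We first make the sequences $\phi_i^2$ pairwise distinct, treating one pair at a time. Suppose that $\phi_i^2=\phi_j^2$ with $i\neq j$, and pick $n$ with $\phi_i(n)\neq0$. Add a small $t>0$ to $P(n)$. Both $e_i(t)$ and $e_j(t)$ solve $\mathcal G(z)=1/t$, where $\mathcal G(z)=\langle\delta_n,(z-H_{V_0+P})^{-1}\delta_n\rangle$. Their derivatives in $t$ are the new values of $\phi_i(n)^2$ and $\phi_j(n)^2$. If these agreed for all small $t$, then $e_i(t)-e_j(t)$ would be constant, and $\mathcal G$ would be periodic by analytic continuation. This is impossible, since $\mathcal G(z)\sim1/z$ at infinity.

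The $\phi_i^2$ have sum $1$, so they are now pairwise non-proportional. Add to $P$ the sequence $t\phi_j^2/\|\phi_j^2\|_2$. To first order, $e_i$ increases by $t\langle\phi_i^2,\phi_j^2\rangle/\|\phi_j^2\|_2$, which is strictly largest for $j=i$. After a truncation, we obtain small local potentials $P_j\ge0$ with $e_i(P_i)>e_i(P_j)$ for $j\neq i$.

Let $\rho:X\to[0,1]$ be continuous with $\rho(x_0)=1$, and put $Q_j=\sum_nP_j(n)\,\rho\circ g^{-n}$. We claim that $A_{ij}\to e_i(P_j)$ as the support of $\rho$ shrinks to $x_0$. The lower bound holds because the potential over $x_0$ tends to $V_0+P_j$. For the upper bound, note that the potential over any $x\in X^\circ$ is $V_x^u$ plus widely separated terms. After translation, each term is $tP_j$ with $0\le t\le1$, added to a potential close to $V_0$. We conclude by \eqref{mono}, (C3) and Lemma \ref{ims}.
\end{proof}

Fix such functions, with $\|Q_j\|<r/4$ and $\|Q_j\|<\dist(K,\Sigma)$. Define the \emph{height} by $h(E)=E-A_{jj}$ on $(a_j,b_j)$, and by $h=+\infty$ below $\Sigma$. Then $h>0$ on $K$, and
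\begin{equation}\label{high}
E\in K,\ h(E)\ge2r\quad\Longrightarrow\quad[E-2r,E]\cap\Sigma=\emptyset .
\end{equation}
Put $K_*=\{E\in K:h(E)\le2r\}$.

\begin{lemma}\label{carrier}
There are a continuous compactly supported $\chi:\R\to[0,1]$ with $\chi(0)=1$, and a number $0<w<\dist(K,\Sigma)/3$, with the following property. For $y=(x,V)\in Y$, $\zeta\in\R$ and $e\in K_*\cap K_j$, there is $t\geq0$ such that
\[
S(y,\zeta,e)(n)=\chi(n-\zeta)\big(Q_j(g^nx)+t\big)
\]
satisfies:
\begin{enumerate}
\item $S$ is continuous and equivariant, and $0\le S\le5r/2$;
\item $e$ is an eigenvalue of $V+S$ with positive derivative in $t$, and it is the only point of $\sigma(V+S)$ in $[K(e)]_{3w}$, where $K(e)=\{E\in K:h(E)\ge h(e)-w\}$;
\item $q_E(V+S,V)$ equals $0$ if $E\in K\setminus\{e\}$ and $h(E)\ge h(e)$, and equals $1$ for $E$ slightly less than $e$.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose $\kappa>0$ smaller than $r$ and than all the numbers $A_{ii}-A_{ij}$ ($i\neq j$), $A_{ii}-a_i$ and $b_i-\max K_i$. Write $S_t$ for the displayed potential. By \eqref{mono} and \eqref{pert},
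\begin{equation}\label{free}
V+\theta S_t\ \text{ has no spectrum in }(A_{ij}+t,b_i)\text{ or below }\Sigma,\qquad0\le\theta\le1.
\end{equation}

Take a finitely supported approximate eigenvector at the energy $A_{jj}\in\Sigma(u+Q_j)$. By minimality, for every $y$, each sufficiently long interval supports a translate of it which is still an approximate eigenvector. Let $\chi=1$ on such a long interval. Then, for $0\le t\le\max K_j-A_{jj}+\kappa/2$, the largest eigenvalue $e(t)$ of $V+S_t$ in $(a_j,b_j)$ exists and satisfies
\[
A_{jj}+t-\kappa/4\le e(t)\le A_{jj}+t .
\]
It is simple, and $e'(t)=\sum_n\chi(n-\zeta)\phi(n)^2>0$, where $\phi$ is the normalized eigenfunction. So $e(t)=e$ has a unique solution. It is continuous in the data, and $t\le h(e)+\kappa/4$. This proves (1).

By \eqref{free}, the spectrum of $V+S$ in the gaps $(a_i,b_i)$, $i\ne j$, has height at most $h(e)-3\kappa/4$. In $(a_j,b_j)$, the other eigenvalues lie below $e$, at a uniformly positive distance by (C3). This gives (2) for small $w$. By \eqref{free} and (C3), the charge vanishes on each $(A_{ij}+t,b_i)$ and below $\Sigma$. Now (3) follows from (C1).
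\end{proof}

\subsection{Cancelling the charges}
The next lemma combines the density of $G(g)$ with a comparison argument of the type used by Glasner and Weiss \cite{GW}.

\begin{lemma}\label{gw}
Let $k$ be an integer-valued step function and $O$ a nonempty step set. There is a step function $k'$ with values in $\{0,1\}$, vanishing off $O$, such that $k-k'=\varphi+b\circ g-b$ for some $\varphi\in C(X)$ and $b\in\cA_1$.
\end{lemma}

\begin{proof}
Choose $\varphi,\Theta$ as in the definition of $G(g)$, with $0<\int(k-\varphi)\,d\nu<\nu(O)$. Then $k_1=k-\varphi+\hat\Theta\circ g-\hat\Theta$ is an integer-valued step function with mean in $(0,\nu(O))$. Define successively
\begin{align*}
b_1&=\min_{n\ge0}\sum_{0\le i<n}k_1\circ g^i,& k_2&=k_1+b_1\circ g-b_1,\\
b_2&=\max_{n\ge0}\sum_{0\le i<n}(k_2-1_O)\circ g^i,& k'&=k_2+b_2\circ g-b_2 .
\end{align*}
By uniform convergence of Birkhoff averages, only boundedly many $n$ matter, so these are step functions. From $b_1=\min(0,k_1+b_1\circ g)$ we get $k_2\ge0$. From $b_2=\max(0,k_2-1_O+b_2\circ g)$ we get $k'=\min(k_2+b_2\circ g,1_O)$. Hence $0\le k'\le1_O$.
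\end{proof}

\begin{proof}[Proof of Proposition \ref{propB}]
Consider two sequences $x_i,x_i'\in X^\circ$ with a common limit $x$. For $k\in\cA_1$ put
\[
\Delta k=\sum_{n\in\Z}\Big(\lim_ik(g^nx_i')-\lim_ik(g^nx_i)\Big).
\]
We pass to subsequences so that the limits exist for the finitely many functions used below. The sum has finitely many nonzero terms. It vanishes if $k$ is continuous, or if $k=b\circ g-b$ with $b\in\cA_1$. Let $V$ and $V'$ be the limits of $V^u_{x_i}$ and $V^u_{x_i'}$.

We claim that for each $E\notin\Sigma$ there is an integer-valued step function $k_E$, independent of the two sequences, with
\begin{equation}\label{dens}
q_E(V',V)=\Delta k_E .
\end{equation}
The potentials occurring in $Y$ form a subshift, which is totally disconnected. On it, the direction of $(\psi_E^-(0),\psi_E^-(-1))$ has a continuous real lift $\vartheta$. The integer $F_{E-V(0)}(\vartheta(V))-\vartheta(V(\cdot+1))$ depends on finitely many coordinates of $V$, so it defines a step function $k_E$. Consider the lifted orbits $\theta^-$ for $V'$ and $V$ that agree near $-\infty$. By telescoping, their difference tends to $\Delta k_E$ at $+\infty$. Since $\theta^--\theta^+$ stays in a compact subset of $(0,1)$, this proves \eqref{dens}.

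If $E\in K\setminus K_*$, then $q_E(V',V)=0$. Indeed, $|V-V'|\le2r$, so by \eqref{high} the energy $E$ stays outside the spectrum along the segments from $V$ and from $V'$ to $\max(V,V')$.

For $e\in K_*$ let $S_e=S((x_0,V_0),0,e)$. Let $\mathcal E\subset K_*$ be the smallest set that contains the endpoints of the components of $K_*$ and that contains, with each $e$, all of $\sigma(V_0+S_e)\cap K$. Each $e$ contributes finitely many new points, all of height less than $h(e)-w$. So $\mathcal E$ is finite.

Let $J_1,\dots,J_M$ be the components of $K_*\setminus\mathcal E$. Number them so that their right endpoints satisfy $h(e_1)\ge\dots\ge h(e_M)$, and pick $E_i\in J_i$. The charge $q_E(V_0+S_{e_l},V_0)$ takes a constant value $n_{il}$ on $J_i$, and vanishes on $K\setminus K_*$. By Lemma \ref{carrier}, $n_{ll}=1$, and $n_{il}=0$ for $i<l$. So there are integer-valued step functions $k_l$ with
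\[
\sum_ln_{il}k_l=-k_{E_i},\qquad1\le i\le M.
\]

Let $K'$ be $K$ minus a small open neighborhood of $\mathcal E$, so that $|K\setminus K'|_s<\delta$. Let $\mathcal F$ consist of the pairs $(V,S_{e_l})$, with $V$ in a small closed neighborhood of $V_0$ in the subshift. By (C3), these pairs have no spectrum in $K'$ and have there the same charges as $(V_0,S_{e_l})$. Take disjoint nonempty step sets $O_1,\dots,O_M$ in a small neighborhood of $x_0$. Let $k_l'$ be given by Lemma \ref{gw} for $k_l$ and $O_l$, and put
\[
u'=u+\sum_l\sum_nS_{e_l}(n)\,k_l'\circ g^{-n}.
\]
If the neighborhood is small enough, the added terms have disjoint supports and Lemma \ref{sparse} applies. Thus $\|u'-f\|<4r$ and $K'\cap\Sigma(u')=\emptyset$. On $K'\cap J_i$, the charge between the two limit potentials of $u'$ is
\[
\Delta k_{E_i}+\sum_ln_{il}\Delta k_l'=\Delta\Big(k_{E_i}+\sum_ln_{il}k_l\Big)=0.
\]
On $K'\setminus K_*$, all the terms in Lemma \ref{sparse}(2) vanish.
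\end{proof}

\section{Removing a stratum}\label{secrem}

Fix an integer $R>0$. Let $\cP$ be the set of triples $p=(x,U_p,\xi)$, where $\xi\in\R$ and
\begin{equation}\label{defect}
U_p=V+D,\qquad(x,V)\in Y,\quad0\le D\le2r,\quad\operatorname{supp}D\subset[\xi-R,\xi+R].
\end{equation}
The decomposition is not unique, and it is not part of $p$. The space of decompositions is compact modulo translation and maps properly onto $\cP$. So continuity on $\cP$ can be checked on decompositions.

A \emph{modification} is a continuous equivariant map $p\mapsto W_p$ such that $W_p$ is a potential supported within a bounded distance of $\xi$. We write $\|W\|=\sup_p\|W_p\|$. The next lemma is the core of the paper. We prove it in Section \ref{secmain}.

\begin{lemma}\label{main}
Assume that all energies in $K$ are neutral for $u$. There are a modification $W$ with $\|W\|<3r$ and a compact set $K'\subset K$ with $|K\setminus K'|_s<\delta$, such that $K'\cap\sigma(U_p+W_p)=\emptyset$ for every $p\in\cP$.
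\end{lemma}

\begin{proof}[Proof of Proposition \ref{propC} assuming Lemma \ref{main}]
The group $\Z$ acts freely on the index sets of $k$-strata, by translation in $n$. Choosing representatives, we find $R$ and a finite union $Z$ of $k$-strata such that $u$ extends continuously off $\bigcup_{|n|\le R}g^nZ$, and no two of the index sets are translates of each other. For $n\ne0$, the set $Z\cap g^nZ$ is then contained in finitely many $(k+1)$-strata. We may assume that $Z\neq\emptyset$.

Take $W$ and $K'$ from Lemma \ref{main}. By compactness and (C3), its conclusion survives uniformly small changes of $W$. By the Stone--Weierstrass theorem, we may therefore assume that $W_p(0)=\mathsf w(x,U_p,\xi)$, where $\mathsf w$ is continuous on $X\times\R^\Z\times\R$, depends on finitely many coordinates, and vanishes for large $|\xi|$.

For $E\in K'$, the charge $q_E(U_p+W_p,V)$ is the same for all $p$ and all decompositions. Indeed, by (C3) it does not change when we contract $D$ to $0$ and then move $\xi$. It is therefore a continuous $T$-invariant function on $Y$, hence constant.

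Let $L$ be given by Lemma \ref{sparse} for the pairs $(V,D+W_p)$ with $\xi\in[0,1]$. We take it much larger than $R$ and than the ranges of sites and of $\xi$ involved in $\mathsf w$. Choose $\varphi,\Theta$ as in the definition of $G(g)$, with $0<\int\varphi\,d\nu<1/(4L)$. A Birkhoff average of $\varphi$ differs from $\varphi$ by a continuous coboundary, which can be absorbed in $\Theta$. So we may assume that $0<\varphi<1/(4L)$ everywhere. Fix an integer $N>1/\min\varphi$. Let $\hat\Theta$ be a lift which is continuous off a finite union $Z_1$ of walls whose indices $i$ do not occur in $Z$.

\emph{Cutting off near $Z$.} Put
\[
d_0(x)=\dist(x,Z),\qquad d_1(x)=\min\Big(\dist(x,Z_1),\min_{0<|n|\le2N}d_0(g^nx)\Big).
\]
The set $Z'=\{d_0=d_1=0\}$ lies in finitely many $(k+1)$-strata. Let $\varrho:[0,\infty]\to[0,1]$ be continuous, equal to $1$ on $[0,1/4]$ and to $0$ on $[1/2,\infty]$. Put $\rho=\varrho(d_0/d_1)$ and $\rho_1=\varrho(2d_0/d_1)$.

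The functions $\rho$, $\rho_1$ and $\rho\hat\Theta$ are continuous off $Z'$. We have $\rho_1=1$ near $Z\setminus Z'$, and $\rho=1$ wherever $\rho_1>0$. Distinct visits to $\{\rho>0\}$ are more than $2N$ apart, since otherwise $d_0(x)<d_0(g^nx)<d_0(x)$ for some $x$ and $n$. It follows that the functions
\[
b=\sum_{|n|<N}\Big(1-\frac{|n|}N\Big)(\rho\hat\Theta)\circ g^n,\qquad u_1=u+(f+r-u)\sum_{|n|\le R}\rho_1\circ g^n
\]
belong to $\cA_{k+1}$, and that $|b\circ g-b|\le1/N$ and $\|u_1-f\|\le r$.

\emph{Placing the modifications.} For $x\in X^\circ$, let $\Psi_x:\R\to\R$ be affine between consecutive integers, with
\[
\Psi_x(0)=(\Theta-b)(x)\bmod1,\qquad\Psi_x(n+1)-\Psi_x(n)=(\varphi-b\circ g+b)(g^nx).
\]
Its slopes lie in a compact subset of $(0,1/(2L))$. The points $\xi_i=\Psi_x^{-1}(i)$, $i\in\Z$, are more than $2L$ apart, and the set they form is equivariant. This set contains every $n$ with $\rho(g^nx)=1$, because $b=\hat\Theta$ where $\rho=1$. Hence $V_x^{u_1}=V_x^u+\sum_iD_i$, with $p_i=(x,V_x^u+D_i,\xi_i)\in\cP$. Define
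\[
u'(x)=u_1(x)+\sum_i\mathsf w(x,V_x^{u_1},\xi_i).
\]
This is a continuous function of $x$ and of finitely many values of $u_1$ and $b$ along its orbit. Thus $u'\in\cA_{k+1}$. By the choice of $L$,
\[
V_x^{u'}=V_x^u+\sum_i(D_i+W_{p_i}).
\]
So $\|u'-f\|<4r$, and $K'\cap\Sigma(u')=\emptyset$ by Lemma \ref{sparse}(1).

\emph{Neutrality.} Two potentials in $Y(u')$ over the same $x\in X$ are limits of such sums, and so have the same form. Index their points $\xi_i$ and $\xi'_i$ using the same lift of $\Theta(x)$. The functions $u$, $u_1$ and $b$ are continuous at $g^nx$ for large $|n|$, so the $i$-th terms agree for large $|i|$. The two sums in Lemma \ref{sparse}(2) therefore have the same number of terms, all equal. What remains is $q_E(V',V)=0$.
\end{proof}

\section{Proof of Lemma \ref{main}}\label{secmain}

\subsection{Slopes}
A modification must not depend on the decomposition \eqref{defect}, so we may only use the values of $V$ to the right of $\xi+R$. We therefore need a substitute for $\psi^-_E$.

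Let $(x,V)\in Y$ and let $E$ be near $K$. Write $\mathcal W(\phi,\psi)=\phi(n+1)\psi(n)-\phi(n)\psi(n+1)$ and $\chi_0(t)=\max(0,t(3-t))$. For an \emph{anchor} $a\in\R$, let $\psi^a_E$ be the solution with
\[
\mathcal W(\psi_E^a,\psi_E^+)=1,\qquad\sum_n\chi_0(n-a)\psi_E^a(n)\psi_E^+(n)=0 .
\]
On $(a,\infty)$, the pair $\psi_E^a,\psi_E^+$ depends only on the restriction of $V$. For $a=-\infty$ put $\psi^a_E=\psi^-_E$, with the same Wronskian. Let
\[
m_E(\zeta)=\sum_{n>\zeta}\big(1-\exp(\zeta-n)\big)\psi_E^+(n)^2 .
\]
This function is continuous and strictly decreasing in $\zeta$. Uniformly in the data, $m_E(\zeta+t)/m_E(\zeta)$ is bounded below for bounded $t\geq0$ and tends to $0$ as $t\to\infty$. The \emph{slope} at $\zeta$ of a solution $\phi=\alpha\psi_E^++\beta\psi_E^a$ is
\[
\slp_\zeta(\phi)=m_E(\zeta)\,\alpha/\beta .
\]
It does not depend on the scaling of $\psi_E^+$. We normalize by $m_E(\zeta)=1$.

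We have $\psi^a_E=\psi^-_E+z(E)\psi^+_E$, where $z=-\sum\chi_0(\cdot-a)\psi^-\psi^+/\sum\chi_0(\cdot-a)(\psi^+)^2$. The numerator is bounded, since $\psi^-\psi^+$ is the diagonal of the resolvent. The denominator grows exponentially in $\zeta-a$. Both facts hold in a complex neighborhood of $K$. So $z\to0$, with all derivatives in $E$, as $\zeta-a\to\infty$. The constructions below are thus continuous up to $a=-\infty$.

Let $W$ be local. Denote by $\phi^a_E$ the solution for $V+W$ that equals $\psi^a_E$ to the left of the support of $W$, and by $\phi^+_E$ the one that equals $\psi_E^+$ to its right. On the opposite side of the support, each of them agrees with a solution for $V$, and we take its slope there. We call $E$ an \emph{$a$-eigenvalue} if $\phi^a_E$ and $\phi_E^+$ are proportional. This means that $\slp_\zeta(\phi_E^+)=0$, or equivalently that $\slp_\zeta(\phi_E^a)=\infty$. For $a=-\infty$ these are the true eigenvalues, and at an eigenvalue $e$ we have
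\begin{equation}\label{der}
\partial_E\slp_\zeta(\phi^+_E)=\|\phi^{a}_e\|_2^2,\qquad\partial_E\frac1{\slp_\zeta(\phi^{a}_E)}=\|\phi^+_e\|_2^2 .
\end{equation}
To see this, let $\phi_e^+=k\phi_e^a$ and $\mathcal W_E=\mathcal W(\phi_E^a,\phi_E^+)$. Green's formula gives $\partial_E\mathcal W_E=\sum_n\phi^a_e(n)\phi_e^+(n)$ at $E=e$. The two functions in \eqref{der} are quotients of $\mathcal W_E$ by coefficients whose values at $e$ are $k$ and $1/k$.

\subsection{Steering two energies}

\begin{lemma}\label{steer}
There are $L_0,C_0,c_0,\eta_0>0$ and a continuous equivariant family of local potentials $S=S(y,a,\zeta,e,c)$, defined for $y=(x,V)\in Y$, $\zeta-a\in[L_0,\infty]$, $e\in K_*$ and $c\in[0,c_0]$, with the following properties.
\begin{enumerate}
\item $S$ is supported in $(\zeta-L_0+3,\zeta+L_0)$, and $\sup\|S\|<3r$. It depends on $V$ only through its restriction to $(a,\infty)$.
\item $e$ is an $a$-eigenvalue of $V+S$, and $\cN(V+S,[K(e)]_{2w})\le1$.
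\item Let $[\lambda,\mu]\subset K_*$ with $0<\mu-\lambda\le\eta_0$, and let $s_\lambda<0<s_\mu$ satisfy $s_\mu-s_\lambda=C_0(\mu-\lambda)$. There is a unique $(e,c)\in(\lambda,\mu)\times[0,c_0]$ such that $\slp_\zeta(\phi_E^+)=s_E$ for $E=\lambda,\mu$. It depends continuously on the data, and $|e-E|=O(|s_E|)$ for $E=\lambda,\mu$.
\end{enumerate}
\end{lemma}

We call $S$ the \emph{carrier} with position $\zeta$ and energy $e$.

\begin{proof}
For $a=-\infty$ and $c=0$, take the potential of Lemma \ref{carrier}. Its eigenvalue has positive derivative in $t$. So for $\zeta-a$ large, the implicit function theorem gives a nearby value of $t$ for which $e$ is an $a$-eigenvalue. This value is smooth in $e$, and unique in a neighborhood of fixed size of the original one. If $(x,V),(x,V')\in Y$ agree on $(a,\infty)$, their original values of $t$ are close, so the new values coincide. This defines the carrier for $c=0$. Let $\phi=\phi_e^a$ be the corresponding solution.

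The parameter $c$ will change the size of $\phi$ while keeping the $a$-eigenvalue. Let $\chi_1:\R\to[0,1]$ be continuous, equal to $1$ on an interval of length $\ell$, with compact support at distance at least $2$ to the left of that of $\chi$. Put
\[
\pi_n=\chi_1(n-\zeta)\Big(\frac{\phi(n)\phi(n+1)}{\phi(n)^2+\phi(n+1)^2}\Big)^2,\qquad\Pi=\sum_n\pi_n,\qquad\Gamma(n)=\frac1\Pi\sum_{k<n}\pi_k .
\]
A solution with $\psi(n)\psi(n+1)\equiv0$ vanishes at every other site and has constant modulus at the remaining sites, so it cannot be $\psi^-_e$. By compactness, for $a=-\infty$ we have $\Pi\to\infty$ uniformly as $\ell\to\infty$. Add to the carrier the potential
\begin{equation}\label{resc}
n\mapsto\frac{\big(1-\exp(c\pi_n/\Pi)\big)\phi(n+1)+\big(1-\exp(-c\pi_{n-1}/\Pi)\big)\phi(n-1)}{\phi(n)} .
\end{equation}
Both $\pi_n$ and $\pi_{n-1}$ are divisible by $\phi(n)^2$. So \eqref{resc} is smooth in $(e,c)$ and of size $O(c/\Pi)$. The sequence $\exp(c\Gamma)\phi$ solves the new equation at the energy $e$, which therefore remains an $a$-eigenvalue.

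For $E$ near $e$, write $\slp_\zeta(\phi_E^+)=(E-e)\Phi(E,e,c)$. The function $\Phi$ is smooth, and its derivatives are continuous in $(y,a,\zeta)$. For $a=-\infty$, \eqref{der} gives
\[
\Phi(e,e,c)=\sum_n\exp(2c\Gamma(n))\phi(n)^2 .
\]
We have $\Gamma\ge0$, and $\Gamma=1$ on $[\zeta,\infty)$. So there are $C_0$ and $c_0$, independent of $\ell$, such that
\begin{equation}\label{open}
\Phi>0,\qquad\partial_c\Phi>0,\qquad\Phi|_{c=0}<C_0<\Phi|_{c=c_0}
\end{equation}
for $E=e$ and $a=-\infty$. Choose $\ell$, and then $L_0$, so large that $S$ is within $\min(w,r/4)$ of the potential of Lemma \ref{carrier}. With \eqref{pert}, this gives (1) and (2). If $L_0$ is large and $\eta_0$ is small, \eqref{open} holds uniformly for all $a\le\zeta-L_0$ and $|E-e|\le\eta_0$.

For (3), put $\eta=\mu-\lambda$ and $\theta=-s_\lambda/(C_0\eta)\in(0,1)$. The two equations are equivalent to
\[
\frac\theta{\Phi(\lambda,e,c)}+\frac{1-\theta}{\Phi(\mu,e,c)}=\frac1{C_0},\qquad e=\lambda+\eta\,\frac{C_0\theta}{\Phi(\lambda,e,c)} .
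\]
By \eqref{open}, for each $e\in[\lambda,\mu]$ the first equation has a unique solution $c(e)$, which is uniformly Lipschitz in $e$. With $c=c(e)$, the right side of the second equation maps $[\lambda,\mu]$ into $(\lambda,\mu)$ with Lipschitz constant $O(\eta)$. For small $\eta_0$ it has a unique fixed point, which is continuous in the data. Finally, $|e-E|=|s_E|/\Phi(E,e,c)$.
\end{proof}

\begin{lemma}\label{resp}
For all $C\geq1$ and $R_0\ge L_0$ there is $\eta>0$ with the following property. Let $[\lambda,\mu]\subset K_*$ with $\mu-\lambda\le\eta$, let $e_0\in(\lambda,\mu)$, and let $a\le\zeta_0$. Let $\phi_\lambda,\phi_\mu$ be solutions for $V$ with
\begin{equation}\label{pole}
C^{-1}\le(E-e_0)\slp_{\zeta_0}(\phi_E)\le C,\qquad E=\lambda,\mu .
\end{equation}
Then there is a carrier, called the \emph{response}, with position $\zeta\ge\zeta_0+R_0$ and energy $e\in(\lambda,\mu)$, such that for $E=\lambda,\mu$ its solution $\phi^+_E$ is proportional to $\phi_E$ to the left of its support.

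The response is continuous and equivariant in the data, and uses $V$ and $\phi_E$ only on $(a,\infty)$. For fixed $C,\lambda,\mu$, the distance $\zeta-\zeta_0$ is bounded while $e_0$ stays away from $\lambda$ and $\mu$. As $e_0$ tends to one of them, $\zeta-\zeta_0\to\infty$ and $e$ tends to the other, uniformly.
\end{lemma}

\begin{proof}
We have $\slp_\zeta(\phi_\lambda)<0<\slp_\zeta(\phi_\mu)$. The difference of these slopes decreases strictly to $0$ as $\zeta\to\infty$, and it is at least $1/(C\eta)$ at $\zeta_0$. For small $\eta$, it takes the value $C_0(\mu-\lambda)$ at a unique $\zeta$, and $\zeta\ge\zeta_0+R_0$. We apply Lemma \ref{steer}(3) at this position.

If $e_0$ stays away from $\lambda$ and $\mu$, both slopes at $\zeta_0$ are bounded, and so is $\zeta-\zeta_0$. If $e_0\to\lambda$, then $\slp_{\zeta_0}(\phi_\lambda)\to-\infty$, so $\zeta-\zeta_0\to\infty$. Since $\slp_{\zeta_0}(\phi_\mu)$ stays bounded, $\slp_\zeta(\phi_\mu)\to0$, and thus $e\to\mu$. The case $e_0\to\mu$ is symmetric.
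\end{proof}

We use responses to two kinds of \emph{sources}.

(I) The source is a carrier with position $\zeta_0$, energy $e_0$ and $c=0$. We take for $\phi_E$ the solution that agrees with $\phi_E^a$ to the right of its support. By \eqref{der} and continuity in $a$, condition \eqref{pole} holds with a uniform $C$ when $L_0$ is large and $\mu-\lambda$ is small. Then $\lambda$ and $\mu$ are $a$-eigenvalues of $V$ plus the two carriers. Let $\eta_1$ be an admissible bound on $\mu-\lambda$ for $R_0=2L_0+4/w$. It depends only on the family of carriers.

(II) The source is $U_p+W_p$, where $W$ is a modification, and it has an eigenvalue $e_0\in K_*$. We take $a=\xi+R$ and $\zeta_0=\xi+R'$, with a constant $R'\ge R$ such that $W_p$ vanishes to the right of $\zeta_0$. We take for $\phi_E$ the solution for $V$ that agrees there with the solution for $U_p+W_p$ decaying at $-\infty$. Changing the anchor from $-\infty$ to $a$ changes slopes by a bounded amount. So by \eqref{der} and compactness, \eqref{pole} holds for small $\mu-\lambda$, with $C$ depending on $W$. Then $\lambda$ and $\mu$ are true eigenvalues of the source plus its response.

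\subsection{Clearing one interval of energies}

\begin{lemma}\label{window}
Let $I\subset K_*$ be a compact interval with $0<|I|\le\eta_1$, on which $h_0\le h\le h_0+w$, and put $K^+=\{E\in K:h(E)\ge h_0\}$. Let $W$ be a modification with $\cN(U_p+W_p,I)\le1$ for all $p$. For all $\epsilon,\tau>0$ there is a modification $W'$, with $\|W'\|<3r$ and with supports disjoint from those of $W$, such that:
\begin{enumerate}
\item some finite union of compact intervals $I'\subset I$ with $|I\setminus I'|_s<\epsilon$ misses $\sigma(U_p+W_p+W'_p)$ for all $p$;
\item $\cN(U_p+W_p+W'_p,J)\le\cN(U_p+W_p,[J]_\tau)$ for all $p$ and all compact intervals $J\subset K^+$ with $\dist(J,I)>\tau$.
\end{enumerate}
\end{lemma}

\begin{proof}
By decreasing $\tau$, we may assume that $\tau<w$ and that $\cN(U_p+W_p,[I]_\tau)\le1$ for all $p$. Let $\eta$ be admissible for the sources (II), with $R_0=L_0+8/\tau$. Cut $I$ into intervals shorter than $\eta$ and shrink each slightly. This gives disjoint compact intervals in the interior of $I$, which we call \emph{cells}, whose complement in $I$ has $|\cdot|_s$ less than $\epsilon/2$. Let $\Lambda$ be the set of their endpoints. Choose $\tau'\in(0,\tau/4)$ so small that the union $I'$ of the cells, each shortened by $4\tau'$ at both ends, satisfies $|I\setminus I'|_s<\epsilon$.

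\emph{A clock.} Define
\[
\omega(p)=\min I+\int_Iq_E(U_p+W_p,V)\,dE .
\]
By neutrality and (C2), this number does not depend on the decomposition \eqref{defect}. It is continuous, invariant under translation, and bounded. By (C1), if $U_p+W_p$ has an eigenvalue $e_0\in I$, then $\omega(p)\in e_0+|I|\Z$. Otherwise $\omega(p)\in\min I+|I|\Z$.

Let $J_1<\dots<J_M$ be the translates of cells by elements of $|I|\Z$ that meet the range of $\omega$. Let $[\lambda_l,\mu_l]$ be the cell corresponding to $J_l$. Then $U_p+W_p$ has an eigenvalue in the interior of a cell exactly when $\omega(p)$ is interior to some $J_l$, and this eigenvalue then lies in $(\lambda_l,\mu_l)$.

\emph{A row of carriers.} Let $R_1<R_2$ be large constants, to be chosen below. The potential $W_p'$ is a sum of $M$ carriers, with anchor $a=\xi+R$ and positions $\zeta_1<\dots<\zeta_M$ to the right of $\zeta_0=\xi+R'$. Unless it is responding, the $i$-th carrier has $c=0$ and $\zeta_i=\zeta_{i-1}+R_2$.

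We truncate responses as follows. Suppose that Lemma \ref{resp} gives the parameters $(e,c)$ at distance $\rho$ from the source. We use instead the distance $\min(\rho,R_2)$ and the parameters $(e,\varrho(\rho)c)$, where $\varrho$ is a continuous cutoff equal to $1$ on $[0,R_1]$ and to $0$ on $[R_2,\infty)$.

The state of the row is determined by the clock.
\begin{itemize}
\item For $\omega\le\min J_1$, the energies are $(\mu_1,\dots,\mu_M)$.
\item For $\omega$ interior to $J_l$, the first carrier responds to $U_p+W_p$, and the others have the energies $(\mu_{l+1},\dots,\mu_M,\lambda_1,\dots,\lambda_{l-1})$. As $\omega$ crosses $J_l$, the first energy passes from $\mu_l$ to $\lambda_l$.
\item Between $J_l$ and $J_{l+1}$, we move the entry $\lambda_l$ to the end of the list by transpositions of neighbors. Each transposition is given its own subinterval of values of $\omega$. Nothing is done if the two entries are equal. Otherwise the energy of the left carrier moves affinely from its own entry to the other one, and the right carrier responds to it. This is allowed because $|I|\le\eta_1$.
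\item For $\omega\ge\max J_M$, the energies remain constant.
\end{itemize}
By the last assertion of Lemma \ref{resp} and the truncation, these prescriptions fit together continuously. They use $V$ only on $(a,\infty)$, where $V=U_p$. So $W'$ is a modification. The carriers have disjoint supports, so $\|W'\|<3r$.

\emph{The spectrum.} Only finitely many pairs $\lambda,\mu$ occur. Choose $R_1>2L_0+4/\tau'$ so large that two conditions hold. First, if $\rho>R_1$, then the energies of the source and of its response lie in $[\Lambda]_{\tau'}$. Second, a carrier at distance at least $R_1$ from its anchor has a true eigenvalue within $\tau'$ of its energy.

Split $D+W_p+W_p'$ into \emph{clusters}. A source and its response form one cluster if $\rho\le R_1$. Otherwise $D+W_p$ and the individual carriers are separate clusters. Distinct clusters are at least $4/\tau'$ apart. By the spectrum of a cluster we mean that of $V$ plus the cluster. Note that $K^+\subset K(e)$ for all $e\in I$.

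A single carrier has exactly one eigenvalue in $[K^+]_w$, by Lemma \ref{steer}(2), and it lies in $[\Lambda]_{2\tau'}$. A cluster of two carriers has at most two eigenvalues in $[K^+]_w$, by Lemma \ref{ims} and the choice of $R_0$ in (I). It also has two distinct $a$-eigenvalues in $\Lambda$. Such clusters lie in a compact family independent of $R_2$, and their distance to the anchor is at least $R_2$. By continuity at $a=-\infty$, for large $R_2$ there is a true eigenvalue near each of the two $a$-eigenvalues. Thus
\begin{equation}\label{clus}
\text{every cluster made of carriers has its spectrum in $[K^+]_w$ inside $[\Lambda]_{2\tau'}$.}
\end{equation}

Consider the cluster containing $D+W_p$. If it includes a response, it has at most two eigenvalues in $I$ by Lemma \ref{ims}, and these are $\lambda_l$ and $\mu_l$. If it does not, its only possible eigenvalue in $I$ is outside the cells or in $[\Lambda]_{\tau'}$. So no cluster has spectrum in $[I']_{\tau'}$, and (1) follows from Lemma \ref{ims}.

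For (2), we also separate $D+W_p$ from its response. All the pieces are then at least $8/\tau$ apart. The response has no spectrum in $[J]_{\tau/2}$, provided that its true eigenvalue is within $\tau/2$ of its energy; we ensure this by increasing $R_0$ at the start of the proof. By \eqref{clus}, the other clusters of carriers have no spectrum in $[J]_{\tau/2}$ either. Lemma \ref{ims} gives (2).
\end{proof}

\begin{proof}[Proof of Lemma \ref{main}]
Let $K^{(n)}=\{E\in K:h(E)\ge2r-nw\}$. We prove by induction that for every $\epsilon>0$ there are a modification $W$ with $\|W\|<3r$ and a finite union of compact intervals $K'\subset K^{(n)}$, such that $|K^{(n)}\setminus K'|_s<\epsilon$ and $K'$ misses every $\sigma(U_p+W_p)$. This suffices, since $K^{(n)}=K$ for $n\ge2r/w$.

For $n=0$ take $W=0$ and $K'=K^{(0)}$. This works by \eqref{pert} and \eqref{high}, because $0\le D\le2r$.

Suppose that $W$ and $K'$ are given for $n$. By (C3), the eigenvalues of $U_p+W_p$ in $K$ are uniformly separated. So we can choose disjoint compact intervals $I_1,\dots,I_k\subset K^{(n+1)}\setminus K^{(n)}$, of length at most $\eta_1$, such that $\cN(U_p+W_p,I_j)\le1$ for all $p$ and $j$. We can also make $|\cdot|_s$ of the rest of $K^{(n+1)}\setminus K^{(n)}$ arbitrarily small.

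Apply Lemma \ref{window} to $I_1,\dots,I_k$ in turn, with $K^+=K^{(n+1)}$, each time replacing $W$ by $W+W'$. By compactness and (C3), a bound on $\cN(U_p+W_p,J)$ that holds for all $p$ also holds on $[J]_\tau$ when $\tau$ is small. So with a small enough $\tau$ at each step, Lemma \ref{window}(2) keeps $K'$ and the sets $I_j'$ already obtained free of spectrum. It also keeps at most one eigenvalue in each interval still to be treated. The supports are disjoint, so the norm stays below $3r$. The set $K'\cup I_1'\cup\dots\cup I_k'$ completes the induction.
\end{proof}

\end{document}
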